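\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\va}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\HH}{\mathcal{H}}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand\qed{\hfill$\Box$\medskip}

\begin{document}
\title{Interior estimates and convergence to harmonic maps for phase transitions with higher dimensional potential wells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study local minimizers of a phase transition energy whose potential vanishes on two disjoint, simply connected manifolds. We assume that the minimal connecting orbits form a connected manifold and are stable to some finite order. In every dimension we prove a sharp interior bound for the second order term of the energy, with a constant that does not depend on the boundary values. It follows that every bounded sequence of local minimizers subconverges strongly to an energy minimizing pair of harmonic maps, coupled by the minimal pair condition across an area minimizing hypersurface. We also identify the first correction to the minimal surface equation. This gives the static form of the Keller-Rubinstein-Sternberg asymptotics without prepared data, and without uniqueness, smoothness or strict stability of the interface.
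\end{abstract}

\section{Introduction}

Lin, Pan and Wang \cite{LPW} and Lin and Wang \cite{LW} began a program to justify the asymptotics of Rubinstein, Sternberg and Keller \cite{KRS1,KRS2} for phase transitions whose wells are manifolds. The expected limit has two parts: a sharp interface, governed by the leading term of the energy, and a harmonic map on each side of it, governed by the next term. To see the harmonic maps one has to control the energy to second order. So far this control has come from carefully prepared boundary or initial data. The goal of this paper is to show that for minimizers it holds automatically.

Let $\Omega\subset\R^n$ be open, $n\ge2$, and consider
$$E_\va(u;\Omega)=\int_\Omega e_\va(u)\,dx,\qquad e_\va(u)=\va|\nabla u|^2+\frac1\va F(u),\qquad u:\Omega\to\R^k .$$
For a scalar double-well potential, minimizers converge to two constants separated by an area minimizing hypersurface \cite{M,St}. When $F$ vanishes on two manifolds $N^\pm$, the formal expansions in \cite{KRS1,KRS2} predict for the gradient flow a front moving by mean curvature, with harmonic map heat flows into $N^\pm$ away from it. This has been justified for radial solutions in \cite{BS}, and for well prepared data and a smooth front in \cite{FLWZ,Liu,XW}, in each case for a particular class of potentials.

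We recall the main static result. Put $N=N^+\cup N^-$. Let $d_F$ be the geodesic distance of the metric $2\sqrt{F(p)}\,|dp|$, and let $c_0=d_F(N^-,N^+)$. A {\it minimal orbit} is a curve $\xi:\R\to\R^k$ with $\xi(\pm\infty)\in N^\pm$ and $\int(|\xi'|^2+F(\xi))=c_0$. Let $d_N$ be the Euclidean distance between $N^+$ and $N^-$.

\medskip
\noindent{\bf Theorem} A (\cite{LPW}; see \cite[Theorem B]{LW}). {\it Let $F=f(d^2(\cdot,N))$, and let the boundary data $g_\va\to g$ be almost optimal in the sense of \cite{LPW}. Assume that the area minimizing interface $\Gamma$ determined by $g$ is unique, smooth and strictly stable. Assume also that the infimum $\mathbf D$ of the Dirichlet energy among maps $v:\Omega^\pm\to N^\pm$ with boundary value $g$ and $|v^+-v^-|=d_N$ on $\Gamma$ is finite. Then
$$\min E_\va=c_0\HH^{n-1}(\Gamma)+\va\mathbf D+o(\va),$$
and minimizers subconverge in $L^1$ to a map attaining $\mathbf D$.}

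\medskip
Problems with a mass constraint are treated in \cite{AS,WW}, and the regularity of the limit maps in \cite{LW}. The hypotheses of Theorem A determine the area of the diffuse interface up to $O(\va)$, so that it can be subtracted. For general minimizers the natural energy bound only gives $\int|\nabla u_\va|^2\le C/\va$. As far as we know, even their compactness in $L^1$ was open.

We make the following assumptions on the potential.
\begin{itemize}
\item[({\bf A})] $F\in C^\infty(\R^k)$ vanishes on $N$ and $F\ge c\min\{d(\cdot,N)^2,1\}$ for some $c>0$. The wells $N^\pm$ are disjoint, compact, connected and simply connected smooth submanifolds without boundary. Points are allowed.
\item[({\bf B})] Up to translation, the minimal orbits form a smooth family $\gamma_m$, indexed by the points $m=(m^+,m^-)$ of a nonempty compact connected submanifold $M\subset N^+\times N^-$ without boundary. As $t\to\pm\infty$, $\gamma_m(t)-m^\pm$ and its derivatives in $(m,t)$ decay exponentially.
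\item[({\bf C})] There are $C$ and $\alpha\in(0,\frac12]$ such that, if $L\ge1$, $\xi\in H^1([-L,L],\R^k)$, $\xi(\pm L)\in N^\pm$ and $\Lambda:=\int_{-L}^L(|\xi'|^2+F(\xi))-c_0\le1$, then
$$\sup_{|t|\le L}|\xi(t)-\gamma_m(t-s)|\le CL\Lambda^\alpha\quad\hbox{for some } m\in M,\ s\in\R .$$
\end{itemize}
The topological conditions are those of \cite[Lemma 1.1]{LW}. Condition ({\bf C}) allows the minimal orbits to be degenerate to any finite order, as the next lemma shows.

\begin{lemma}\label{examples} Assume $({\bf A})$.

(i) Let $F=f(d^2(\cdot,N))$ with $f$ smooth. Suppose that $M=\{p\in N^+\times N^-:|p^+-p^-|=d_N\}$ is a connected submanifold without boundary, and that $|p^+-p^-|-d_N\ge c\,d(p,M)^l$ on $N^+\times N^-$ for some $c>0$, $l\ge2$. Then $({\bf B})$ and $({\bf C})$ hold.

(ii) If $F$ is real analytic, then $({\bf B})$ implies $({\bf C})$.
\end{lemma}

The inequality in (i) always holds for analytic wells, by the \L ojasiewicz inequality. Part (ii) applies, for instance, to $(|p|^2-1)^2(|p|^2-4)^2$ and $|p|^2(|p|^2-1)^2$ for $k\ge3$, whose minimal orbits are radial.

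We call a bounded map $u\in H^1_{loc}(\Omega,\R^k)$ a {\it minimizer} if it minimizes $E_\va$ under compactly supported perturbations. Set
$$\Psi=\min\{d_F(\cdot,N^-),c_0\},\qquad \psi=\Psi(u),\qquad D_\va(u)=e_\va(u)-|\nabla\psi|\ge0 .$$
By the coarea formula, $\int D_\va(u)$ is what remains of the energy after the areas of the level sets of $\psi$ are subtracted. Our first main result is the following.

\begin{theorem}\label{main1}
Assume $({\bf A})$, $({\bf B})$ and $({\bf C})$. For each $R>0$ there is $C=C(n,F,R)$ such that, for all $\va,r>0$, every minimizer $u$ of $E_\va$ in $B_{2r}$ with $|u|\le R$ satisfies
\begin{equation}\label{universal}
\int_{B_r}D_\va(u)\,dx\le C\va\,r^{n-2}.
\end{equation}
\end{theorem}

The second identifies the limit. We write $\nu=\nabla\psi/|\nabla\psi|$ (any unit vector where $\nabla\psi=0$), $\dv_\nu B=\dv B-\nu\cdot(\nabla B)\nu$, and $(\nabla u\odot\nabla u)_{ij}=\partial_iu\cdot\partial_ju$.

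\begin{theorem}\label{main2}
Assume $({\bf A})$, $({\bf B})$ and $({\bf C})$. Let $u_\va$, $\va\to0$, be any uniformly bounded sequence of minimizers of $E_\va$ in $\Omega$. After passing to a subsequence, there are an area minimizing boundary $\Gamma$, possibly empty, dividing $\Omega$ into open sets $\Omega^\pm$, and a map $u:\Omega^\pm\to N^\pm$, with the following properties.
\begin{itemize}
\item[(i)] $e_\va(u_\va)\,dx\rightharpoonup c_0\HH^{n-1}|_\Gamma$, and $u_\va\to u$ strongly in $H^1_{loc}(\Omega^\pm)$.
\item[(ii)] $\va^{-1}D_\va(u_\va)\to|\nabla u|^2$ strongly in $L^1_{loc}(\Omega)$. In particular, for each compact $K\subset\Omega$,
$$E_\va(u_\va;K)=\int_0^{c_0}\HH^{n-1}(K\cap\{\psi_\va=s\})\,ds+\va\int_{K\setminus\Gamma}|\nabla u|^2+o(\va).$$
\item[(iii)] The traces satisfy $(u^+,u^-)\in M$ a.e. on $\Gamma$. The map $u$ minimizes the Dirichlet energy among all maps $v:\Omega^\pm\to N^\pm$ with $(v^+,v^-)\in M$ on $\Gamma$ that agree with $u$ outside a compact subset of $\Omega\setminus\sing\Gamma$.
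\item[(iv)] For every vector field $B\in C_c^\infty(\Omega\setminus\sing\Gamma,\R^n)$,
$$\frac1\va\int_\Omega \dv_{\nu_\va}B\;|\nabla\psi_\va|\longrightarrow-\int_{\Omega\setminus\Gamma}\big(|\nabla u|^2I-2\nabla u\odot\nabla u\big):\nabla B .$$
\end{itemize}
\end{theorem}

Recall that $\sing\Gamma$ is empty for $n\le7$ and has dimension at most $n-8$ in general \cite{Mag}. When $M$ is the graph of a diffeomorphism between submanifolds of $N^\pm$, part (iii) places $u$ in the class studied in \cite{LW}. The local argument for \cite[Theorem 1.2]{LW} then shows that $u$ is continuous up to $\Gamma$ outside a set of dimension at most $n-3$. Part (iv) says that the averaged mean curvature of the diffuse interface is $\va/c_0$ times the jump of the normal stress of the harmonic maps. A law of this kind was derived formally for a matrix model in \cite{WOW}.

In the plane the method also classifies entire minimizers, as in De Giorgi's conjecture.

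\begin{corollary}\label{plane}
Under $({\bf A})$, $({\bf B})$ and $({\bf C})$, every minimizer of $E_1$ in $\R^2$ is constant or equals $\gamma_m(x\cdot v-s)$ for some $m\in M$, $|v|=1$ and $s\in\R$.
\end{corollary}

\begin{remark}{\rm
The order $\va$ in \eqref{universal} is optimal, by (ii). Such a bound is not to be expected for wells with nontrivial fundamental group, such as circles or $\R P^2$, since a vortex contributes $\va|\log\va|$; see \cite{CFW} for a single well. Theorem A does not require our conditions on the wells and the orbits, so it is not formally contained in Theorem \ref{main2}. We do not treat the gradient flow.}
\end{remark}

There is no maximum principle here, so Savin's method \cite{Sa} is not available. We use instead De Giorgi's excess decay scheme, which was adapted to the scalar Allen-Cahn equation in \cite{KW} and to the abelian Higgs model in \cite{DHP}. Our excess is the relative energy of \cite{FLS}, used for manifold wells in \cite{Liu}. From harmonic map theory we take the averaged projections of Hardt, Kinderlehrer and Lin \cite{HKL,HL}, who proved universal interior bounds for simply connected targets. The main new ingredient is a comparison inequality, Proposition \ref{comparison}, which is accurate to $o(\va)$. To prove it we cut the transition layer out of $u$, modify the remaining pair of maps subject to the constraint $M$, and insert a new layer. We then measure the excess relative to curved minimal hypersurfaces. This gives superlinear decay, which is fast enough to recover an $O(\va)$ bound at the unit scale.

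The paper is organized as follows. In \S2 we discuss minimal orbits and prove Lemma \ref{examples}. In \S3 we prove the comparison inequality, and in \S4 the decay of the excess. Theorems \ref{main1} and \ref{main2} and Corollary \ref{plane} are proved in \S5.

\section{Minimal orbits}

\subsection{Basic Inequalities}
Replacing $(F,\va)$ by $(F/c_0^2,\va/c_0)$, we assume that $c_0=1$. All maps below take values in a ball whose radius depends only on $F$ and $R$. Constants $c,C$ may depend on $n,F,R$. The letter $\kappa$ denotes a positive exponent, which may be decreased finitely many times. We write $e=e_\va(u)$ and $D=D_\va(u)$.

Almost everywhere we have $|\partial_v\psi|\le2\sqrt{F(u)}|\partial_vu|\le\va|\partial_vu|^2+F(u)/\va$ for all $v\in\R^n$. If $v,v'$ are orthonormal, we apply this to $v$ and to $v\pm v'$ and get
\begin{equation}\label{polar}
\va\big(|\nabla u|^2-|\partial_vu|^2\big)\le e-\partial_v\psi,\qquad |2\va\,\partial_vu\cdot\partial_{v'}u-\partial_{v'}\psi|\le e-\partial_v\psi .
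\end{equation}
Since $d_F(p,N^\pm)\le Cd(p,N^\pm)^2$ on bounded sets, ({\bf A}) gives
\begin{equation}\label{wells}
\begin{cases}
1-\Psi(p)+d(p,N^+)^2\le CF(p)&\hbox{if }\Psi(p)\ge\frac14,\\
\Psi(p)+d(p,N^-)^2\le CF(p)&\hbox{if }\Psi(p)\le\frac34 .
\end{cases}
\end{equation}
A minimal orbit satisfies $2\gamma''=\nabla F(\gamma)$ and $\Psi(\gamma)'=|\gamma'|^2+F(\gamma)$. After a translation depending smoothly on $m$, we may therefore assume that
\begin{equation}\label{center}
\int_\R\big(\one_{t>0}-\Psi(\gamma_m(t))\big)\,dt=0 .
\end{equation}

\begin{lemma}\label{tail}
Let $\xi$ be a curve on an interval $I$ with $\Lambda:=\int_I\big(|\xi'|^2+F(\xi)-\Psi(\xi)'\big)\le\frac14$ and $\Psi(\xi(t_0))=\frac12$. Then $|\Psi(\xi)-\one_{t>t_0}|+d(\xi,N^\pm)^2\le CF(\xi)$ for $\pm(t-t_0)>0$, and
$$\int_{I\cap\{|t-t_0|>T\}}\big(|\xi'|^2+F(\xi)\big)\le2\Lambda+Ce^{-cT}\qquad\hbox{for all } T\ge0.$$
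\end{lemma}
\pf The function $\Psi(\xi)$ decreases by at most $\Lambda$ over any subinterval, so \eqref{wells} gives the first claim. For $t>t_0$, the energy $G(t)$ to the right of $t$ satisfies $G\le\Lambda+1-\Psi(\xi)\le\Lambda-CG'$. We integrate this inequality, and argue in the same way for $t<t_0$.\qed

\subsection{Proof of Lemma \ref{examples}}
(i) Put $b_0=d_N/2$ and $g(s)=f((b_0-|s|)^2)^{1/2}$ for $|s|\le b_0$. Since $g^2$ is the restriction of $F$ to a shortest segment, $g$ is smooth and positive inside, with simple zeros at $\pm b_0$. Let $\phi'=g(\phi)$, $\phi(0)=0$, and
$$\gamma_m(t)=\tfrac12(m^++m^-)+\phi(t)(m^+-m^-)/d_N .$$
For a curve $\xi$ from $N^-$ to $N^+$ put $r=(b_0-d(\xi,N^+))_+-(b_0-d(\xi,N^-))_+$. Then $|r'|\le|\xi'|$. On $\{r\ne0\}$ we have $F(\xi)=g(r)^2$. On $\{r=0\}$ we have $F(\xi)\ge c$ and $r'=0$ a.e. Hence $c_0=2\int g$, and
$$\Lambda=\int\big(|\xi'|^2+F(\xi)-2g(r)r'\big)\ge c\int\big[(|\xi'|^2-|r'|^2)+(r'-g(r))^2\big].$$
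The case $\Lambda=0$ gives ({\bf B}).

In ({\bf C}) the curve is bounded, so we may assume that $\delta=(L\Lambda)^{1/2}$ is small. We have
$$\|r'-g(r)\|_{L^1}+\big\||\xi'|-r'\big\|_{L^1}\le C\delta .$$
If $r(s)=0$, then $|r-\phi(\cdot-s)|\le C\delta$. This follows from Gronwall's inequality on a fixed interval about $s$, and from the monotonicity of $g$ near $\pm b_0$ outside that interval. We also have $|\xi(t)-\xi(\pm L)|\le b_0\mp r(t)+C\delta$. Thus $(\xi(L),\xi(-L))$ is within $C\delta^{1/l}$ of some $m\in M$, and $|\xi(t)-m^\pm|\le b_0\mp\phi(t-s)+C\delta^{1/l}$. These two inequalities force $|\xi(t)-\gamma_m(t-s)|\le C\delta^{1/(2l)}$. So ({\bf C}) holds with $\alpha=1/(4l)$.

(ii) By ({\bf A}), $N^+$ is a nondegenerate critical manifold of $F$, hence analytic. The strong stable manifolds of the equilibria $(p,0)$, $p\in N^+$, of $2\xi''=\nabla F(\xi)$ depend analytically on $p$. They fill out an analytic graph $\xi'=X(\xi)$ over a neighborhood of $N^+$, and the flow of $X$ is Lipschitz uniformly for $t\ge0$. The graph lies in $\{|\xi'|^2=F(\xi)\}$. It is Lagrangian, because the symplectic form is invariant and its restriction to the graph vanishes along $N^+\times\{0\}$. Hence $X=-\frac12\nabla\Phi^+$, where $\Phi^+\ge0$ is analytic, vanishes on $N^+$, and satisfies $|\nabla\Phi^+|^2=4F$. Define $\Phi^-$ near $N^-$ in the same way.

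Let $\xi$ be as in ({\bf C}), with $\Lambda$ small, and extend it by constants. By Lemma \ref{tail}, after a translation $\xi(t)$ is close to $N^\pm$ for $\pm t\ge T$, where $T$ is fixed. Put
$$\mathcal J(\xi)=\int_{-T}^T(|\xi'|^2+F(\xi))+\Phi^-(\xi(-T))+\Phi^+(\xi(T))-1 .$$
Completing the square gives
$$\Lambda=\mathcal J(\xi)+\int_T^\infty\big|\xi'+\tfrac12\nabla\Phi^+(\xi)\big|^2+\int_{-\infty}^{-T}\big|\xi'-\tfrac12\nabla\Phi^-(\xi)\big|^2 .$$
Any curve on $[-T,T]$ with ends near $N^\pm$ can be continued by the two gradient flows. So $\mathcal J\ge0$, and its zeros continue to minimal orbits. A sequence with $\mathcal J\to0$ subconverges strongly in $H^1(-T,T)$. The functional $\mathcal J$ is analytic with Fredholm Hessian, so the \L ojasiewicz-Simon inequality \cite{Si} shows that $\xi|_{[-T,T]}$ is within $C\Lambda^\alpha$ of a zero, for some $\alpha\in(0,\frac12]$. Outside $[-T,T]$ the curve solves the gradient flow equations up to an error of $L^1$ norm at most $(2L\Lambda)^{1/2}$. The uniform Lipschitz bound for the flows and variation of constants now give ({\bf C}).\qed

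\section{The comparison inequality}

\subsection{The Excess}
Let $U$ be a bounded open set. Let $\Sigma$ be a $C^4$ hypersurface in a neighborhood of $\overline U$ that divides $U$ into $U^+$ and $U^-$. Let $z$ be the signed distance to $\Sigma$, positive in $U^+$, let $H$ be the mean curvature, and put $\one_+=\one_{U^+}$. We allow $\Sigma=\emptyset$, with $z\equiv+\infty$ or $z\equiv-\infty$. All terms involving $\Sigma$ are then absent.

Fix a compact $K\subset U$ and a small $a\in(0,\frac12)$. In the {\it tube} $\{|z|<a\}$ we use normal coordinates $(y,z)\in\Sigma\times(-a,a)$. Then $dx=J\,dy\,dz$ with $|J-1|\le C(H^2+z^2)$. Fix a Lipschitz function $\vartheta:U\to[0,4]$, independent of $z$ in the tube, whose sublevel sets $O_t=\{\vartheta<t\}$ satisfy $K\subset O_1$ and $O_3\Subset U$. To get one, take a function equal to $0$ near $K$ and to $4$ near $\partial U$, and compose it with a map that collapses the tube onto $\Sigma$ along normals and fixes $\{|z|\ge2a\}$. Constants in this section also depend on $U$, $K$, $a$, and bounds for the $C^4$ geometry and the tubular radius of $\Sigma$.

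Let $0\le\chi\le1$ be an even cut-off function supported in $(-a,a)$ and equal to $1$ on $[-\frac a2,\frac a2]$. Put $\chi_0=(1-z^2)\chi$, and define
$$q=e-\chi_0(z)\partial_z\psi,\qquad b=\min\{|z|,1\}\,|\psi-\one_+|,$$
$$P=\sup_{\Sigma\cap U}H^2+\int_Ub,\qquad Y=\va+P+\int_Uq .$$
Outside the tube $q=e$. Inside it $q=D+(1-\chi_0\,\nu\cdot\nabla z)|\nabla\psi|$, so that
\begin{equation}\label{coercive}
cq\le D+\big(|\nu-\nabla z|^2+z^2\big)e\le Cq,\qquad 0\le e-\partial_z\psi\le Cq .
\end{equation}
In particular, different choices of $a$ give comparable quantities. If $\Sigma'$ is a normal graph over $\Sigma$ with small $C^2$ norm $\mu$, then the corresponding densities satisfy
\begin{equation}\label{change}
q'\le Cq+C\mu^2e,\qquad b'\le2b+2\mu\one_{|z|\le\mu}.
\end{equation}
We have $|\dv(\chi_0\nabla z)|\le|H|+C|z|$ and $\int_{-a}^a|H||\psi-\one_+|\,dz\le2H^2+\int_{-a}^a b\,dz$. So if $0\le\omega\le1$ is a Lipschitz function of $\vartheta$ supported in $O_3$, integration by parts gives
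\begin{equation}\label{calib}
\Big|\int\omega e-\int_\Sigma\omega-\int\omega q\Big|\le CP .
\end{equation}

For a map $V$ defined off $\Sigma$ we write $\mathbf V(y,s)=(V(y,s),V(y,-s))\in\R^{2k}$, $0\le s<a$. Gradients of such maps are taken off $\Sigma$. We denote by $\mathcal A(O)$ the class of maps $V\in H^1(O\cap U^\pm,N^\pm)$ with $\mathbf V(\cdot,0)\in M$ a.e. on $\Sigma\cap O$.

\subsection{Removal of the Transition Layer}
Let $\tau=C_1\va|\log\va|$, with $C_1$ a large constant. For $y\in\Sigma\cap O_3$ put
$$Q(y)=\int_{-a}^a(q+b)\,dz,\qquad h_0(y)=\int_{-a}^a(\one_{z>0}-\psi)\,dz .$$
We integrate by parts in $z$, and use \eqref{polar} and $|\nabla_y\psi|\le2\sqrt F|\nabla_yu|$. This gives
\begin{equation}\label{column}
\int_{-a}^ae\,dz\le1+CQ,\quad |\nabla h_0|\le C\int_{-a}^a|\nabla_y\psi|\,dz\le C(\sqrt Q+Q),\quad h_0^2\le C\int_{-a}^ab\,dz .
\end{equation}

\begin{lemma}\label{lip}
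There is $\delta_0>0$ such that, if $Y\le\delta_0$, there are functions $h$ and $Q^*\ge Q+\va^2$ on $\Sigma\cap O_2$ with the following properties. Integrals in $y$ are over $\Sigma\cap O_2$, and $|z|<a$.
\begin{itemize}
\item[(a)] $\int_SQ^*\le C\int_{S'}Q+C\va^2$ for each measurable $S$, where $S'$ is the $CY^{1/(n-1)}$-neighborhood of $S$.
\item[(b)] $|\nabla h|^2\le\min\{1,CQ^*\}$, $\int h^2\le C(P+Y^{1+\kappa})$ and $|h|\le CY^{1/(n+1)}$.
\item[(c)] $\int_{|z-h|>\tau}e\,dz\le CQ^*$ for a.e. $y$, and
$$\iint|\psi-\one_{z>h}|\le CY,\qquad\iint_{|z-h|>\tau}|\psi-\one_{z>h}|\le CY^{1+\kappa}.$$
\item[(d)] Put $\sigma=|\log\va|^2(Q^*)^\alpha$. For a.e. $y$ there is $m(y)\in M$ such that
$$|u(y,h(y)+z)-\gamma_{m(y)}(z/\va)|\le C\sigma(y)\quad\hbox{for }|z|\le2\tau .$$
\end{itemize}
\end{lemma}
\pf We work on a fixed finite union of small geodesic discs that covers $\Sigma\cap O_2$ and lies well inside $O_3$. Fix a small $\delta>0$. Let $G$ be the set of Lebesgue points of $Q$ where its local maximal function is at most $\delta$, and put $Q^*=Q+\va^2+\one_{G^c}$. A disc on which the mean of $Q$ exceeds $\delta$ has radius at most $CY^{1/(n-1)}$. So Vitali's covering lemma gives (a), and $|G^c|\le CY$.

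By \eqref{column}, both $|h_0|$ and the maximal function of $|\nabla h_0|$ are at most $C\sqrt\delta$ on $G$. Hence $h_0|_G$ has an extension $h$ with $|h|+|\nabla h|\le C\sqrt\delta$. Since $\nabla h=\nabla h_0$ a.e. on $G$, the first part of (b) follows.

Let $y\in G$. As $\int b\,dz\le\delta$, there is $z_0$ with $\psi(y,z_0)=\frac12$. Lemma \ref{tail}, applied to $t\mapsto u(y,\va t)$, gives $|\psi-\one_{z>z_0}|\le C\va e$. Thus $|h-z_0|\le C\va$, and
\begin{equation}\label{good}
\int|\psi-\one_{z>h}|\,dz\le C_2\va,\qquad\int_{|z-h|>\tau}\Big(e+\frac{|\psi-\one_{z>h}|}\va\Big)dz\le C(Q+\va^2).
\end{equation}
On $G^c$ the first inequality of (c) follows from \eqref{column}. The function
$$\mathcal G(y)=\Big(\int|\psi-\one_{z>h}|\,dz-C_2\va\Big)_+$$
vanishes on $G$ and satisfies $|\nabla\mathcal G|\le C(1+Q)$. So $\int|\nabla\mathcal G|\le CY$, and the Sobolev-Poincar\'e inequality on each disc gives $\int\mathcal G\le C|G^c|^{1/(n-1)}Y$. Therefore
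$$\int_{G^c}|h-h_0|\le\int_{G^c}\int|\psi-\one_{z>h}|\,dz\,dy\le CY^{1+\kappa}.$$
Together with \eqref{good} and \eqref{column}, this proves (c) and the $L^2$ bound in (b). The sup bound follows because $h$ is Lipschitz.

Part (d) is trivial unless $\sigma(y)$ is small, so let $y\in G$. By \eqref{good} there are $z_\pm$ with $2\tau<\pm(z_\pm-h)<3\tau$ and $d(u(y,z_\pm),N^\pm)^2\le CQ^*$. Take the curve $t\mapsto u(y,h+\va t)$ between these two points, join its ends linearly to $N^\pm$ in unit time, and extend it by constants. Its energy is at most $1+CQ^*$. By ({\bf C}) with $L=3\tau/\va+1$, it is within $CL(Q^*)^\alpha$ of some $\gamma_m(\cdot-s)$. Since $h(y)=h_0(y)$, \eqref{good} now gives
$$\Big|\int_{|t|<2\tau/\va}\big(\one_{t>0}-\Psi(\gamma_m(t-s))\big)\,dt\Big|\le C\sigma .$$
The integral is nondecreasing in $s$. Its derivative is at least $\frac12$ for $|s|\le1$, and its value at $s=0$ is $O(\va^2)$ by \eqref{center}. Hence $|s|\le C\sigma$, which proves (d).\qed

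Let $\Theta_h(y,z)=(y,z+\chi(z)h(y))$, extended by the identity. It is bi-Lipschitz and preserves $\vartheta$. We define the {\it outer map} $w$ of $u$ on $O_2\setminus\Sigma$ by
$$w(y,z)=u\big(y,z+\chi(z)(h(y)\pm\tau)\big)\quad\hbox{for }0<\pm z<a,\qquad w=u\ \hbox{ outside the tube}.$$
In the tube it uses only the values of $u$ on $\{|z-h|>\tau\}$. So Lemma \ref{lip} and \eqref{wells} give
\begin{equation}\label{w1}
\va\int_{-a}^a|\nabla w|^2dz\le CQ^*(y),\qquad\sup_{0\le s\le\tau}|\mathbf w(y,s)-m(y)|\le C\sigma(y),
\end{equation}
\begin{equation}\label{w2}
\int_{O_2\cap U^\pm}d(w,N^\pm)^2+\int_{O_2\cap\{|z|>\tau\}}|w-u\circ\Theta_h|^2\le C(P+Y^{1+\kappa}).
\end{equation}
Indeed, the last integral is at most $C\tau^2\va^{-1}\int Q^*$, and $\va\le Y$. Similarly, by H\"older's inequality,
\begin{equation}\label{sigma}
\va|\log\va|\int\sigma^2\,dy\le C\va|\log\va|^5Y^{2\alpha}\le CY^{1+\kappa}.
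\end{equation}

\subsection{Boundary Extension Lemma}
We use the following result of Hardt and Lin \cite[Lemma 6.1]{HL}; see also \cite[\S2]{CO}. Let $X$ be a compact $(j-2)$-connected submanifold without boundary, contained in a Euclidean ball. There are a finite Lipschitz complex $\mathcal S$ of codimension $j$, disjoint from $X$, and a retraction $\Pi$ of the ball minus $\mathcal S$ onto $X$, with $|\nabla\Pi|\le C/d(\cdot,\mathcal S)$.

For $\zeta$ in a small ball, $\Pi_\zeta=(\Pi(\cdot-\zeta)|_X)^{-1}\circ\Pi(\cdot-\zeta)$ is again a retraction onto $X$, and
\begin{equation}\label{retract}
|\nabla\Pi_\zeta(p)|\le\frac C{d(p-\zeta,\mathcal S)},\qquad|\Pi_\zeta(p)-p|\le Cd(p,X),\qquad\int\frac{d\zeta}{d(p-\zeta,\mathcal S)^{j-1}}\le C .
\end{equation}
We apply this to $M$ with $j=2$, and to $N^\pm$ with $j=3$. In the latter case we write $\Pi_\zeta^\pm$. As in \cite{HKL,HL}, averaging shows that for any bounded $H^1$ map $W$ there is $\zeta$ with
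\begin{equation}\label{HKL}
\Pi^\pm_\zeta(W)\in H^1,\qquad\int|\nabla\Pi_\zeta^\pm(W)|^2\le C\int|\nabla W|^2 .
\end{equation}

\begin{lemma}\label{extension}
Let $O=\{t_1<\vartheta<t_2\}\subset O_2$, and let $W\in H^1(O\setminus\Sigma,\R^k)$ be bounded. Let $\ell$ be a Lipschitz function on $\Sigma\cap O$ with $0\le\ell\le\frac a4$ and $|\nabla\ell|\le C$. Assume that $\mathbf W(\cdot,0)\in M$ a.e. on $\{\ell=0\}$, and that the right side of \eqref{ext1} is finite. Then there is $V\in\mathcal A(O)$ with
\begin{equation}\label{ext1}
\int_O|\nabla V|^2\le C\int_O|\nabla W|^2+C\int_{\{\ell>0\}}\frac{d(\mathbf W(y,0),M)^2}{\ell(y)}\,dy .
\end{equation}
Moreover $|V-W|\le Cd(W,N^\pm)$ in $U^\pm\setminus\{|z|<2\ell\}$, and for a.e. $y$ and every $m\in M$,
$$\sup_{s<2\ell(y)}|\mathbf V(y,s)-m|\le C\sup_{s<2\ell(y)}|\mathbf W(y,s)-m| .$$
\end{lemma}
\pf Let $\Pi_\zeta$ be the retractions onto $M$. Choose $c_1>0$ with $d(p-\zeta,\mathcal S)\ge c_1$ for $p$ near $M$. For $p\in\R^{2k}$ and $0<t\le1$ put
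$$\mathcal K_\zeta(p,t)=tp+(1-t)\min\Big\{1,\frac{d(p-\zeta,\mathcal S)}{c_1t}\Big\}\Pi_\zeta(p).$$
This map is locally Lipschitz for $t>0$, and $|\nabla\mathcal K_\zeta|\le C/(t+d(p-\zeta,\mathcal S))$. Near $M$ it equals $tp+(1-t)\Pi_\zeta(p)$. Hence $|\mathcal K_\zeta(p,t)-p|\le Cd(p,M)$. Integrating first in $t$ and using \eqref{retract} with $j=2$, we get
\begin{equation}\label{homotopy}
\iint|\nabla_p\mathcal K_\zeta|^2dt\,d\zeta\le C,\qquad\iint|\partial_t\mathcal K_\zeta|^2dt\,d\zeta\le Cd(p,M)^2 .
\end{equation}
By Fubini's theorem there is $\varrho\in(1,2)$ such that $g(y)=\mathbf W(y,\varrho\ell(y))$ belongs to $H^1_{loc}(\{\ell>0\})$ and $\int\ell|\nabla g|^2\le C\int_O|\nabla W|^2$. We also have
$$d(g,M)^2\le2d(\mathbf W(y,0),M)^2+4\ell\int_0^{2\ell}|\partial_s\mathbf W|^2ds .$$
Replace $\mathbf W(y,s)$ by $\mathcal K_\zeta\big(g(y),s/(\varrho\ell(y))\big)$ for $0<s<\varrho\ell(y)$. By \eqref{homotopy}, the mean over $\zeta$ of the energy in this region is at most $C\int(\ell|\nabla g|^2+d(g,M)^2/\ell)$. For a.e. $\zeta$ we have $g(y)-\zeta\notin\mathcal S$ for a.e. $y$, so the new trace on $\{\ell>0\}$ is $\Pi_\zeta(g)\in M$. For a suitable $\zeta$ we thus obtain a map with traces in $M$ that satisfies \eqref{ext1}. Finally we apply \eqref{HKL} on each side of $\Sigma$. This does not change the traces, and \eqref{retract} gives the pointwise bounds.\qed

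\subsection{Insertion of a Transition Layer}
For $\pm t>0$, extend $m\mapsto\gamma_m(t)-m^\pm$ from $M$ to a smooth function $Z(\cdot,t)$ on $\R^{2k}$, by the nearest point projection and a cut-off. For $V\in\mathcal A(O_t)$, $t\le2$, put
$$\widehat V=V+\chi(z)\,Z\big(\mathbf V(y,|z|),z/\va\big).$$
The two traces of $\widehat V$ on $\Sigma$ agree, so $\widehat V\in H^1(O_t)$. Let $\rho=\exp(-c|z|/\va)$, with $c>0$ small.

\begin{lemma}\label{insert}
For a.e. $y\in\Sigma\cap O_t$,
\begin{equation}\label{ins1}
\int_{-a}^ae_\va(\widehat V)J\,dz\le1+\va\int_{-a}^a(1+C\rho)|\nabla V|^2J\,dz+C(\va^2+H^2).
\end{equation}
If $\tilde h$ is Lipschitz with $|\tilde h|\le|h|$ and $|\nabla\tilde h|\le C$, then $v=\widehat V\circ\Theta_{\tilde h}^{-1}$ satisfies
\begin{equation}\label{ins2}
\int_{-a}^ae_\va(v)J\,dz\le1+C\Big(\va\int_{-a}^a|\nabla V|^2dz+|\nabla\tilde h|^2+\tilde h^2+\va^2+H^2\Big).
\end{equation}
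\end{lemma}
\pf By ({\bf B}) and $F(V)=0$,
\begin{equation}\label{ins3}
|\nabla_y(\widehat V-V)|\le C\rho|\nabla\mathbf V|,\qquad\big|e_\va(\widehat V)-\va|\nabla V|^2\big|\le C\rho\big(\va^{-1}+\va|\nabla\mathbf V|^2\big).
\end{equation}
Fix $y$, and put $m=\mathbf V(y,0)$, $\gamma=\gamma_m(z/\va)$ and $\varphi=\widehat V-\gamma$. On $I=[-\frac a2,\frac a2]$ the equation for $\gamma_m$ gives
$$\int_I\Big(\va|\partial_z\widehat V|^2+\frac{F(\widehat V)}\va\Big)\le1+C\va^2+\int_I\Big(\va|\partial_z\varphi|^2+\frac{\mathcal R}\va\Big),\quad\mathcal R=F(\widehat V)-F(\gamma)-\nabla F(\gamma)\cdot\varphi .$$
For fixed $z$, regard $\mathcal R$ as a function of $p=\mathbf V\in N^+\times N^-$. It vanishes at $p=m$ together with its differential. Its $C^2$ norm is at most $C\rho^2$, because $F$ vanishes on $N^\pm$ and $Z$ decays exponentially. Hence $|\mathcal R|\le C\rho^2|\mathbf V-m|^2$. Since $\varphi=V-m^\pm+Z(\mathbf V,z/\va)-Z(m,z/\va)$, we also have
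$$|\partial_z\varphi-\partial_zV|\le C\rho^2\big(|\nabla\mathbf V|+|\mathbf V-m|/\va\big).$$
Moreover $|\mathbf V(y,s)-m|^2\le s\int_0^s|\partial_s\mathbf V|^2$, so that $\va^{-1}\int\rho^2|\mathbf V-m|^2\le C\va\int\rho|\nabla\mathbf V|^2$. These estimates and \eqref{ins3} give
$$\int_{-a}^a\big(e_\va(\widehat V)-\va|\nabla V|^2\big)dz\le1+C\va^2+C\va\int_{-a}^a\rho|\nabla V|^2dz .$$
Using \eqref{ins3} and $|J-1|\le C(H^2+z^2)$, we obtain \eqref{ins1}.

For \eqref{ins2}, note that $\Theta_{\tilde h}$ acts on $I$ as a translation. The potential and the normal derivative are unchanged there. The tangential energy density is at most $C\va(|\nabla_y\widehat V|^2+|\partial_z\widehat V|^2|\nabla\tilde h|^2)$, and the weight is at most $1+C(H^2+z^2+\tilde h^2)$. Outside $I$ the energy changes by a bounded factor. So \eqref{ins2} follows from the same estimates.\qed

\subsection{Energy Comparison}
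Let $0\le\omega\le1$ satisfy $|\nabla\omega|\le C/\va$, and put $S=\{0<\omega<1\}$. The gradient term is convex and $D^2F$ is bounded on bounded sets. Hence, for bounded maps $u,v$ and $\mathcal I=\va^{-1}\int_S|u-v|^2$,
\begin{equation}\label{glue}
\int\big[e_\va(\omega v+(1-\omega)u)-\omega e_\va(v)-(1-\omega)e_\va(u)\big]\le C\mathcal I+C\Big(\mathcal I\int_S\big(e_\va(u)+e_\va(v)\big)\Big)^{\frac12}.
\end{equation}

\begin{proposition}\label{comparison}
Let $u$ be a minimizer in $U$ with $Y\le\delta_0$, and let $w$ be its outer map. Let $1\le t<t+6\lambda\le2$ and $A=O_{t+6\lambda}\setminus O_t$. Then, for every $V\in\mathcal A(O_2)$,
$$\int_{O_t}q\le\va\int_{O_t}(1+C\rho)|\nabla V|^2+C\mathcal B,$$
where
$$\mathcal B=\int_A\big(q+\va|\nabla V|^2\big)+\frac1{\lambda^2}\Big(\va\int_A|w-V|^2+(PY)^{\frac12}+Y^{1+\kappa}\Big).$$
\end{proposition}
\pf If $\lambda<Y^{1/(n+1)}$, then $\mathcal B\ge Y$ and there is nothing to prove. So let $\lambda\ge Y^{1/(n+1)}$. Decreasing $\delta_0$ if necessary, we have $\va\le\lambda/2$, and Lemma \ref{lip}(a) gives
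\begin{equation}\label{local}
\int_{\Sigma\cap\{t+\lambda\le\vartheta\le t+5\lambda\}}Q^*\le C\mathcal B .
\end{equation}

{\it Step} 1: {\it choice of a shell}. On $O_2\cap U^\pm$ put
$$g=\sigma^2\one_{|z|\le\tau}+\big(|w-u\circ\Theta_h|^2+d(w,N^\pm)^2+\va^2\big)\one_{|z|>\tau}.$$
By \eqref{w2} and \eqref{sigma}, $\int g\le C(P+Y^{1+\kappa})$. By \eqref{column}, $\int_{O_2}e\le C$. Averaging, we find $s\in(t+4\lambda,t+5\lambda-\va)$ such that the shell $S=\{s<\vartheta<s+\va\}$ satisfies
\begin{equation}\label{shell}
\begin{gathered}
\frac1\va\int_Sg\le\frac C\lambda(P+Y^{1+\kappa}),\qquad\int_Se+\HH^{n-1}(\Sigma\cap S)\le\frac{C\va}\lambda,\\
\va\int_{\Sigma\cap O_2}\frac{\sigma^2}{\va+|\vartheta-s|}\le\frac C\lambda Y^{1+\kappa}.
\end{gathered}
\end{equation}
The last inequality uses \eqref{sigma} again.

{\it Step} 2: {\it the competitor}. Let $\eta$ be the piecewise linear function of $\vartheta$ equal to $1$ for $\vartheta\le t+2\lambda$ and to $0$ for $\vartheta\ge t+3\lambda$. Apply Lemma \ref{extension} on $O=\{t<\vartheta<t+5\lambda\}$ to
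$$W=\eta V+(1-\eta)w,\qquad\ell=\frac a4\min\big\{(\vartheta-t-\lambda)_+,\ \va+|\vartheta-s|\big\}.$$
We estimate the last integral in \eqref{ext1} in three regions. Where $\eta=1$, the trace of $\mathbf W$ lies in $M$. Where $0<\eta<1$, we have $\ell\ge c\lambda$, and
$$\frac{d(\mathbf W(y,0),M)^2}\ell\le\frac C\lambda|\mathbf w-\mathbf V|^2(y,0)\le C\int_{-a}^a\Big(|\partial_z(w-V)|^2+\frac{|w-V|^2}{\lambda^2}\Big)dz .$$
Where $\eta=0$, the integrand is at most $C\sigma^2/(\va+|\vartheta-s|)$ by \eqref{w1}. By \eqref{w1}, \eqref{local} and \eqref{shell}, the resulting map $V'$ therefore satisfies $\va\int_O|\nabla V'|^2\le C\mathcal B$. It equals $V$ for $\vartheta<t+\lambda$, and we extend it by $V$ to $O_{t+5\lambda}$.

Put $\tilde h=(1-\eta)h$ and $v=\widehat{V'}\circ\Theta_{\tilde h}^{-1}$. By Lemma \ref{lip}(b) and the lower bound for $\lambda$, we have $|\nabla\tilde h|\le C$ and $\int_{\Sigma\cap O}(|\nabla\tilde h|^2+\tilde h^2)\le C\mathcal B$. Let $\omega$ be the piecewise linear function of $\vartheta$ equal to $1$ for $\vartheta\le s$ and to $0$ for $\vartheta\ge s+\va$. We use \eqref{ins1} in $O_t$, \eqref{ins2} in the rest of the tube, and $e_\va(v)=\va|\nabla V'|^2$ outside the tube. This gives
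\begin{equation}\label{upper}
\int\omega e_\va(v)\le\int_\Sigma\omega+\va\int_{O_t}(1+C\rho)|\nabla V|^2+C\mathcal B,\qquad\int_Se_\va(v)\le\frac{C\va}\lambda+C\mathcal B .
\end{equation}

{\it Step} 3: {\it gluing}. On $S$ we have $\tilde h=h$, $W=w$ and $2\ell\le\tau$. For $|z|\le\tau$, Lemma \ref{extension} and \eqref{w1} give $|\mathbf V'-m(y)|\le C\sigma$. So both $\widehat{V'}$ and $u\circ\Theta_h$ are within $C\sigma$ of $\gamma_{m(y)}(z/\va)$. For $|z|>\tau$ we have $|\widehat{V'}-w|\le C\va+Cd(w,N^\pm)$. Hence $|u-v|^2\circ\Theta_h\le Cg$ on $S$, and $\mathcal I\le C\lambda^{-1}(P+Y^{1+\kappa})$.

Since $\va\le Y$ and $P\le Y$, the right side of \eqref{glue} is at most $C\mathcal B$, after halving $\kappa$. The minimality of $u$ gives $\int\omega e\le\int\omega e_\va(v)+C\mathcal B$. We conclude by \eqref{calib} and \eqref{upper}.\qed

\begin{corollary}\label{cacc}
Every minimizer in $U$ satisfies $\int_Kq\le C\big(\va+(PY)^{1/2}+Y^{1+\kappa}\big)$.
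\end{corollary}
\pf This is trivial if $Y>\delta_0$. Otherwise take $V=m^\pm$ on $U^\pm$, for a fixed $m\in M$. Then $X(t)=\int_{O_t}q$ satisfies
$$X(t)\le\frac C{C+1}X(t+6\lambda)+\frac C{\lambda^2}\big(\va+(PY)^{1/2}+Y^{1+\kappa}\big).$$
The claim follows from the hole filling lemma \cite[Chapter V, Lemma 3.1]{G}.\qed

\section{Decay of the excess}

By $P$ and $Y$ {\it at scale $r$} in a ball $B_r(x)$ we mean the quantities on $U=B_1$ for the map $u(x+r\,\cdot)$, the parameter $\va/r$ and the rescaled hypersurface. We use the following fact, which is proved by induction. Let $\va_j=\theta^{-j}\va_0$, $0<\theta<1$, and suppose that $Y_{j+1}\le C(\va_j+Y_j^{1+\kappa})$ whenever $Y_j$ is small. If $Y_0$ is small, then, as long as $\va_j$ is small,
\begin{equation}\label{iterate}
Y_j\le Y_0^{(1+\kappa/2)^j}+2C\va_j .
\end{equation}

\subsection{Small Excess Estimates}
\begin{lemma}\label{onephase}
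There is $\delta_1>0$ such that, if $u$ is a minimizer in $U=B_1$, $\Sigma=\emptyset$ and $Y\le\delta_1$, then $\int_{B_{1/2}}e\le C\va$ and $\int_{B_{1/2}}b\le C\va^{1+\kappa}$.
\end{lemma}
\pf Suppose that $U^+=U$. The set $\{\psi<\frac12\}$ has small measure. By the coarea formula and the relative isoperimetric inequality, $|\{\psi<\frac14\}|\le CY^{n/(n-1)}$. With \eqref{wells} this gives $P\le CY^{1+\kappa}$. So Corollary \ref{cacc} yields
\begin{equation}\label{onestep}
\int_{B_{1/2}}b\le CY^{1+\kappa},\qquad\int_{B_{1/2}}e\le C(\va+Y^{1+\kappa}).
\end{equation}
We may assume that $\va$ is small. We iterate \eqref{onestep} about each point of $B_{3/4}$, from radius $\frac14$ down to a radius comparable to $\va^\beta$, where $\beta>0$ is small. By \eqref{iterate}, $Y\le C\va^{1-\beta}$ at that scale. Summing over a cover, we get $\int_{B_{3/4}}(e+b)\le C\va^{1-2\beta}$. We now repeat the proof of \eqref{onestep} with $U=B_{3/4}$. This gives the lemma if $(1-2\beta)(1+\kappa)>1$.\qed

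We write $B'_r$ for balls in $\R^{n-1}$ centered at the origin.

\begin{lemma}\label{improve}
There are $\delta_2,\theta\in(0,\frac18)$ with the following property. Let $u$ be a minimizer in $U=B_1$. Let $\Sigma$ be a minimal graph of a function $g$ over $B_2'$, with $g(0)=0$ and $|\nabla g|\le\delta_2$, and let $Y\le\delta_2$. Then there is a minimal graph $\Sigma'$ of a function $g'$ over $B'_{2\theta}$ with $\|g'-g\|_{C^4}\le CY^{1/2}$ such that, at scale $\theta$ in $B_\theta((0,g'(0)))$,
$$P'\le CY^{1+\kappa},\qquad Y'\le C(\va+Y^{1+\kappa}).$$
\end{lemma}
\pf By interior estimates, the derivatives of $g$ are $O(\delta_2)$ on $B'_{3/2}$. Take $K=\overline B_{1/2}$. The map $u$ is smooth, and its stress tensor $T=eI-2\va\nabla u\odot\nabla u$ is divergence free. We test with $\phi(y)\chi(z)\nabla z$, where $\phi$ is supported in $\Sigma\cap K$ and $\|\phi\|_{W^{1,\infty}}\le1$. By \eqref{polar} and \eqref{coercive},
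$$\int\chi\big(\phi\,\partial_z\psi\,\Delta z-\nabla\psi\cdot\nabla\phi\big)dx=O(Y).$$
Here $\Delta z=-|A_\Sigma|^2z+O(z^2)$, where $A_\Sigma$ is the second fundamental form. We also have $z^2e+|z||\nabla_y\psi|\le Cq$, and
$$\int\chi\nabla_y\psi\,dz=-\nabla h_0+O(Q),\qquad\int\chi z\,\partial_z\psi\,dz=h_0+O(Q).$$
It follows that
\begin{equation}\label{jacobi}
\Big|\int_\Sigma\big(\nabla h_0\cdot\nabla\phi-|A_\Sigma|^2h_0\phi\big)\Big|\le CY\|\phi\|_{W^{1,\infty}} .
\end{equation}
On the disc $\Sigma\cap B_{1/2}$ the Dirichlet problem for $\mathcal L=\Delta_\Sigma+|A_\Sigma|^2$ is uniquely solvable, and its solution operator maps $L^\infty$ to $C^1$. Let $\mathcal L\varphi_0=0$, with $\varphi_0=h_0$ on the boundary. By duality, \eqref{jacobi} gives $\|h_0-\varphi_0\|_{L^1}\le CY$. In particular $\varphi_0$ and its derivatives are $O(Y^{1/2})$ in the interior.

The linearization at $\Sigma$ of the minimal surface equation for normal graphs is $\mathcal L$. By the inverse function theorem, this equation has a solution $\varphi$ on $\Sigma\cap B_{1/4}$ with the boundary values of $\varphi_0$ and $\|\varphi-\varphi_0\|_{C^4}\le CY$. Let $\Sigma'$ be its graph. By Lemma \ref{lip}(c), $\|h-\varphi\|_{L^1}\le CY$. Since $h-\varphi$ is Lipschitz, $\mu:=\sup|h-\varphi|\le CY^{1/n}$.

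Choose $\theta$ so that $B_{10\theta}$ lies in the tube and in $B_{1/4}$. On $B_{4\theta}$,
$$b'\le|z-\varphi|\,|\psi-\one_{z>\varphi}|\le(|z-h|+\mu)|\psi-\one_{z>h}|+\mu|\one_{z>h}-\one_{z>\varphi}| .$$
By Lemma \ref{lip}(c), $\int_{B_{4\theta}}b'\le C(\tau+\mu)Y+CY^{1+\kappa}\le CY^{1+\kappa}$. By \eqref{change}, $\int_{B_{4\theta}}q'\le CY$. It remains to apply Corollary \ref{cacc} to $\Sigma'$, with $U=B_{4\theta}$ and $K=\overline B_{2\theta}$, and to rescale.\qed

\subsection{The Leading Order Limit}
From now on $u_\va$ is a sequence as in Theorem \ref{main2}. The next lemma is standard for point wells. We include a proof because $u_\va$ is not yet known to converge.

\begin{lemma}\label{first}
Along a subsequence, $\psi_\va\to\one_{\Omega^+}$ in $L^1_{loc}$ and $e_\va(u_\va)\,dx\rightharpoonup|\nabla\one_{\Omega^+}|$, where $\Omega^+$ locally minimizes perimeter in $\Omega$.
\end{lemma}
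\pf Elliptic estimates give $|\nabla u_\va|\le C/\va$ locally. Compare $u_\va$ on a ball with a constant in $N$, interpolating across a shell of width $\va$. This shows that the energies are locally bounded. Since $|\nabla\psi_\va|\le e$ and $F(u_\va)\to0$ in $L^1_{loc}$, we may assume that $\psi_\va\to\one_{\Omega^+}$ and $e\,dx\rightharpoonup\mu\ge|\nabla\one_{\Omega^+}|$.

Let $O\Subset\Omega$ be smooth with $\mu(\partial O)=0$. Let $E$ be a set of locally finite perimeter that differs from $\Omega^+$ in a compact subset of $O$. Fix $m\in M$. The usual construction \cite{M} with the profile $\gamma_m$ gives maps $v_\va\to m^+\one_E+m^-\one_{E^c}$ whose energy measures converge to $|\nabla\one_E|$ near $\overline O$.

Let $A=\{0<d(x,O)<3\lambda\}$. Let $\eta$ be a cut-off function equal to $1$ on the inner third of $A$ and to $0$ on the outer third. Let $\phi^\pm$ be cut-off functions on $\R^k$ with disjoint supports, equal to $1$ near $N^\pm$. Put
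$$W=\eta\big(\psi_\va m^++(1-\psi_\va)m^-\big)+(1-\eta)u_\va,\qquad W'=W+\sum_\pm\phi^\pm(u_\va)\big(\Pi^\pm_{\zeta_\pm}(W)-W\big),$$
with $\zeta_\pm$ as in \eqref{HKL} on $A$. Where $u_\va$ is near $N$ we have $W'\in N$, so $F(W')\le CF(u_\va)$. Hence $E_\va(W';A)\le CE_\va(u_\va;A)+C\va/\lambda^2$. Moreover $W'-v_\va\to0$ in $L^2$ on the inner third, and $W'-u_\va\to0$ in $L^2$ on the outer third.

We glue $v_\va$ to $W'$ and $W'$ to $u_\va$ by \eqref{glue}, across shells of width $\va$ chosen by averaging. The cost is $o(1)$. Using minimality and letting $\va\to0$ and then $\lambda\to0$, we get $\mu(O)\le|\nabla\one_E|(O)$. This proves that $\Omega^+$ is minimizing, and the choice $E=\Omega^+$ gives $\mu=|\nabla\one_{\Omega^+}|$.\qed

We let $\Gamma$ be the support of $\mu$, and take for $\Omega^\pm$ the open representatives of the two phases.

\subsection{Approximate Interfaces}
The limit $\Gamma$ may be far from the transition layer of $u_\va$, compared with any power of $\va$. We now replace it by a hypersurface adapted to $u_\va$.

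\begin{proposition}\label{interface}
Let $U\Subset\Omega\setminus\sing\Gamma$. There are normal graphs $\Sigma_\va$ over $\Gamma$ near $\overline U$, converging to $\Gamma$ in $C^4$, such that the quantities for $(u_\va,\Sigma_\va)$ on $U$ satisfy
$$P\le C\va^{1+\kappa},\qquad Y\le C\va$$
for small $\va$. Here $C$ may depend on $U$ and $\Gamma$.
\end{proposition}
\pf Let $U\Subset U'\Subset\Omega\setminus\sing\Gamma$, and let $\beta>0$ be small. All estimates below are uniform for $x\in\Gamma$ near $\overline{U'}$. Exponents denoted by $C$ are independent of $\beta$.

{\it Step} 1: {\it iteration}. Choose $r_0$ so small that $\Gamma\cap B_{3r_0}(x)$ is a graph over $T_x\Gamma$ with slope at most $\delta_2/2$. Put $r_j=\theta^jr_0$. Let $j_*$ be the last index with $r_j\ge\va^\beta$, and put $r=r_{j_*}$. Start from $\Sigma_0=\Gamma$ and $x_0=x$. By Lemma \ref{first}, the excess $Y_0$ at scale $r_0$ tends to zero with $\va$.

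Lemma \ref{improve} produces minimal graphs $\Sigma_j$, and centers $x_j\in\Sigma_j$ on the normal line to $\Gamma$ at $x$. The excess $Y_j$ at scale $r_j$ in $B_{r_j}(x_j)$ obeys \eqref{iterate}, with $\va_j=\va/r_j$. If $\beta<\frac17$, then
$$\sum_{j\le j_*}r_j^{-3}Y_j^{1/2}\longrightarrow0\qquad\hbox{as }\va\to0.$$
So the hypotheses of Lemma \ref{improve} persist up to $j_*$. The $\Sigma_j$ are normal graphs over $\Gamma$ with $C^4$ norms $o(1)$, and $|x_{j_*}-x_j|=o(r_j)$, uniformly in $j$. Since $j_*\ge c\beta|\log\va|$, we have $Y_j\le C\va/r$ for $j=j_*-1$ and $j=j_*$. Hence
\begin{equation}\label{last}
Y_{j_*}\le C\va/r,\qquad P_{j_*}\le C(\va/r)^{1+\kappa}.
\end{equation}
Let $g_x$ be the function on $\Gamma$ whose normal graph is $\Sigma_{j_*}$.

{\it Step} 2: {\it patching}. Let $\tilde x\in\Gamma$ with $|x-\tilde x|\le r/4$. We claim that $|x_j-\tilde x_j|\le r_j/2$ for all $j\le j_*$. This is clear for $j=0$; suppose that it holds for some $j$. At scale $r_j$ we have $\int|\psi-\one_+|\le CP_j^{1/2}$, and likewise for $\tilde\Sigma_j$. So the volume between $\Sigma_j$ and $\tilde\Sigma_j$ in $B_{r_j/2}(x_j)$ is at most $C(P_j+\tilde P_j)^{1/2}r_j^n$. The two graphs are therefore within $o(r_j)$ of each other, and the claim follows for $j+1$.

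For $j=j_*$ this volume bound controls $g_x-g_{\tilde x}$ in $L^1$. The difference solves a linear elliptic equation, so its $C^4$ norm on $\Gamma\cap B_{r/4}(x)$ is at most $r^{-C}\va^{(1+\kappa)/2}$. Take a maximal $r/20$-separated set of points $x^i\in\Gamma$, and a partition of unity $\phi_i$ subordinate to the discs of radius $r/8$ about them, with $\|\phi_i\|_{C^4}\le Cr^{-4}$. Let $\Sigma_\va$ be the normal graph of $g=\sum\phi_ig_{x^i}$. On the $i$-th disc,
\begin{equation}\label{patch}
\|g-g_{x^i}\|_{C^4}\le r^{-C}\va^{(1+\kappa)/2}.
\end{equation}
Thus $\Sigma_\va\to\Gamma$ in $C^4$ if $\beta$ is small, and $H^2\le r^{-C}\va^{1+\kappa}$.

{\it Step} 3: {\it summation}. We claim that on the ball of radius $r/400$ about any $x'\in U'$,
\begin{equation}\label{small}
\int q\le r^{-C}\va,\qquad\int b\le r^{-C}\va^{1+\kappa}.
\end{equation}
Let $s=d(x',\Sigma_\va)$. If $s\le r/100$, this follows from \eqref{last}, \eqref{patch} and \eqref{change}.

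If $r/100<s\le r_0/4$, let $x$ be the projection of $x'$ on $\Gamma$, and let $j\le j_*$ be the largest index with $r_j\ge4s$. Then $s$ is comparable to $r_j$. The ball $B_{s/2}(x')$ lies in $B_{r_j}(x_j)$, at distance at least $s/4$ from $\Sigma_j$, and on the same side of $\Sigma_j$ as of $\Sigma_\va$. By \eqref{coercive}, its excess at scale $s/2$ relative to the empty hypersurface is at most $CY_j=o(1)$. So Lemma \ref{onephase} gives \eqref{small}. If $s>r_0/4$, Lemma \ref{onephase} applies on a ball of fixed size, by Lemma \ref{first}.

Summing \eqref{small}, we get $Y\le\va^{1-C\beta}$ and $P\le\va^{1+\kappa-C\beta}$ on $U'$. For small $\beta$ this implies $(PY)^{1/2}+Y^{1+\kappa}\le\va$. Corollary \ref{cacc} with $K=\overline U$ then gives $\int_Uq\le C\va$.\qed

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main1}}
Let $\Lambda(\va)$ be the supremum of $(\va')^{-1}\int_{B_1}D_{\va'}(u)$ over all $\va'\ge\va$ and all minimizers $u$ of $E_{\va'}$ in $B_2$ with $|u|\le R$. It is nonincreasing in $\va$, and finite by elliptic estimates. By scaling, a minimizer of $E_\va$ in $B_{2r}(x)$ satisfies
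\begin{equation}\label{scale}
\frac1\va\int_{B_r(x)}D_\va(u)\le r^{n-2}\Lambda(\va/r).
\end{equation}
So we must show that $\Lambda$ is bounded. If it is not, there are $\va_i\to0$ and minimizers $u_i$ with
$$\frac1{\va_i}\int_{B_1}D_{\va_i}(u_i)\ge\frac12\Lambda(\va_i)\to\infty .$$
Pass to a subsequence as in Lemma \ref{first}. The set $\sing\Gamma\cap\overline B_1$ is compact and $\HH^{n-2}$-null. We cover it by finitely many open balls centered in $\overline B_1$, with radii $r_l<\frac12$ and $\sum r_l^{n-2}\le\frac14$. On these balls we use \eqref{scale}. On the rest of $\overline B_1$ we use $D\le q$ and Proposition \ref{interface}. We obtain
$$\tfrac12\Lambda(\va_i)\le C+\tfrac14\Lambda(\va_i)$$
with $C$ independent of $i$. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{main2}}
We take the subsequence given by Lemma \ref{first}.

{\it Proof of} (i). By Lemma \ref{onephase}, $e/\va$ is bounded in $L^1_{loc}(\Omega^\pm)$. So we may assume that $u_\va\rightharpoonup u$ in $H^1_{loc}(\Omega^\pm)$, and $u$ takes values in $N^\pm$. Let $U\Subset\Omega^\pm$, and apply Proposition \ref{comparison} with $\Sigma=\emptyset$, $w=u_\va$ and $V=u$. Here $Y\le C\va$ and $P=o(\va)$. For a fixed small $\lambda$, one of the values $t\in\{1,1+6\lambda,\dots\}$ satisfies $\int_A(q+\va|\nabla V|^2)\le C\lambda\va$. For this $t$,
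$$\int_{O_t}\big(|\nabla u_\va|^2+\va^{-2}F(u_\va)-|\nabla u|^2\big)\le C\lambda+o(1).$$
Since $\lambda$ is arbitrary, $u_\va\to u$ strongly in $H^1_{loc}(\Omega^\pm)$ and $\va^{-2}F(u_\va)\to0$ in $L^1_{loc}(\Omega^\pm)$. This proves (i), and it also gives
\begin{equation}\label{bulk}
e/\va\to|\nabla u|^2,\qquad|\nabla\psi_\va|/\va\to0\qquad\hbox{in }L^1_{loc}(\Omega^\pm).
\end{equation}

{\it Proof of} (ii) {\it and} (iii). Let $K\subset U\Subset\Omega\setminus\sing\Gamma$. Let $\Sigma_\va$ be given by Proposition \ref{interface}, and let $w_\va$ be the outer maps. Choose diffeomorphisms $\Xi_\va$ that tend to the identity in $C^1$ and carry $\Gamma$ to $\Sigma_\va$ near $\overline U$. By \eqref{w1}, the maps $w_\va\circ\Xi_\va$ are bounded in $H^1$ on each side of $\Gamma$. They converge to $u$ in measure, because $\sup|h|+\tau\to0$. By \eqref{w1} and \eqref{sigma}, $d(\mathbf w_\va(\cdot,0),M)\to0$ in $L^2$. As $K$ is arbitrary and the trace operator is compact, $u$ is locally in $H^1$ up to the regular part of $\Gamma$, and $(u^+,u^-)\in M$ there.

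Let $v$ be a finite energy competitor as in (iii), with $v=u$ outside $K$. Apply Proposition \ref{comparison} to $V=v\circ\Xi_\va^{-1}$, choosing $t$ as above. We have $\int_A|w_\va-V|^2\to0$, and $\int\rho|\nabla V|^2\to0$ by dominated convergence. Hence
$$\int_{O_t}\Big(\frac q\va-|\nabla u|^2\Big)\le\int_K\big(|\nabla v|^2-|\nabla u|^2\big)+C\lambda+o(1).$$
By \eqref{bulk} and dominated convergence, the negative part of $q/\va-|\nabla u|^2$ tends to zero in $L^1(U)$. Letting $\va\to0$ and then $\lambda\to0$, we obtain
\begin{equation}\label{strong}
\limsup_{\va\to0}\int_K\Big|\frac q\va-|\nabla u|^2\Big|\le\int_K\big(|\nabla v|^2-|\nabla u|^2\big).
\end{equation}
This proves (iii). The choice $v=u$ shows that $q/\va\to|\nabla u|^2$ in $L^1(K)$, so $q/\va$ is equi-integrable on $K$. Since $0\le D\le q$, \eqref{bulk} gives (ii) away from $\sing\Gamma$. By Theorem \ref{main1} and Fatou's lemma, the integrals of $D/\va$ and $|\nabla u|^2$ over a small ball of radius $r$ are at most $Cr^{n-2}$. As $\HH^{n-2}(\sing\Gamma)=0$, (ii) holds in all of $\Omega$.

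{\it Proof of} (iv). Let $K$ contain a neighborhood of the support of $B$, and let $a$ be small. Put $T'=T-|\nabla\psi|(I-\nu\otimes\nu)$. By \eqref{polar} with $v=\nu$, and since $(\sqrt{F/\va}-\sqrt\va|\partial_\nu u_\va|)^2\le D$,
\begin{equation}\label{stress}
T'=O(\sqrt{De})\,\nu\otimes\nu+O(D).
\end{equation}
Write $B=B'+B''$, where $B''=z\chi(z)g(y)\nabla z$ and $g=\nabla z\cdot(\nabla B)\nabla z$ on $\Sigma_\va$. In the tube, a direct computation gives
$$|\nu\cdot(\nabla B')\nu|\le C(|\nu-\nabla z|+|z|),\qquad|\dv_\nu B''|\le C(|\nu-\nabla z|^2+z^2+H^2).$$
Since $\dv T=0$,
$$\frac1\va\int\dv_\nu B\,|\nabla\psi|=\frac1\va\int\dv_\nu B''\,|\nabla\psi|-\frac1\va\int T':\nabla B'.$$
By \eqref{stress} and \eqref{coercive}, both integrands on the right are bounded by $C(q+H^2e)/\va$. Here $q/\va$ is equi-integrable and $\int H^2e=o(\va)$. So the limit can be computed in $\Omega^\pm$. There $|\nabla\psi|/\va\to0$ and $T'/\va\to T_0:=|\nabla u|^2I-2\nabla u\odot\nabla u$ in $L^1_{loc}$. The limit is therefore $-\int T_0:\nabla(B-B_0'')$, where $B_0''=\lim B''$.

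Finally, $T_0$ is integrable on $K$ and divergence free in $\Omega^\pm$, and $|B_0''|\le Cd(\cdot,\Gamma)$. Cutting off near $\Gamma$ shows that $\int T_0:\nabla B_0''=0$. This proves (iv).\qed

\subsection{Proof of Corollary \ref{plane}}
Let $u$ be a minimizer of $E_1$ in $\R^2$, and apply the proof of Theorem \ref{main2} to $u_\va=u(\cdot/\va)$. Since $n=2$, $\Gamma$ has no singular points. By \eqref{strong}, $q/\va$ is equi-integrable on $B_1$. Hence $\va^{-1}\int_{B_{L\va}}q\to0$ for each $L>0$.

The fields $\chi_0\nabla z$ of the curves $\Sigma_\va$ are uniformly Lipschitz. Along a subsequence, their values at the origin tend to a vector $v$ with $|v|\le1$. Scaling back, we find that
$$\int_{B_L}\big(e_1(u)-v\cdot\nabla\Psi(u)\big)=0\qquad\hbox{for all }L>0 .$$
The integrand is nonnegative, so it vanishes. If $|v|<1$, then $e_1(u)=0$ and $u$ is constant. If $|v|=1$, then \eqref{polar} shows that $u=\xi(x\cdot v)$, with $|\xi'|^2+F(\xi)=\Psi(\xi)'$. The curve $\xi$ has finite energy, so the limits of $\Psi(\xi)$ at $\pm\infty$ lie in $\{0,1\}$. Thus $\xi$ is constant or has energy $1$. In the second case Lemma \ref{tail}, with $\Lambda=0$, shows that $\xi$ converges to points of $N^\pm$ at $\pm\infty$. So it is a minimal orbit, and we conclude by ({\bf B}).\qed

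\end{document}
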